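\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\ham}{\operatorname{ham}}
\newcommand{\reg}{\operatorname{reg}_{\rm even}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{Packings of Hamilton cycles in arbitrary dense graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to an additive constant, the maximum number of edge-disjoint Hamilton cycles in every graph or digraph in which this number is linear in the order: if $G$ has $n$ vertices and a fractional packing of Hamilton cycles of size $k\ge\alpha n$, then $G$ contains $k-C(\alpha)$ edge-disjoint Hamilton cycles. No degree threshold or expansion is assumed. We also characterise exactly the regular graphs and digraphs of degree at least $\alpha n$ which have a Hamilton decomposition: every obstruction is visible in a quotient with a bounded number of vertices. In particular, for every fixed $\alpha>0$ the existence of such a decomposition can be decided in polynomial time. The proofs use the theorem of K\"uhn and Osthus on Hamilton decompositions of robust outexpanders.
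\end{abstract}
\maketitle

\section{Introduction}

By Dirac's theorem~\cite{Dirac}, minimum degree $n/2$ forces a Hamilton cycle in a graph of order $n\ge3$, and Nash-Williams~\cite{NW} found that it even forces linearly many edge-disjoint ones. Write $\ham(G)$ for the maximum number of edge-disjoint Hamilton cycles in $G$, and $\reg(G)$ for the largest even degree of a regular spanning subgraph of $G$. Then $\ham(G)\le\reg(G)/2$. K\"uhn, Lapinskas and Osthus~\cite{KLO} showed that the two sides have the same minimum over all large graphs of order $n$ and minimum degree $\delta\ge(1/2+\eps)n$. Csaba, K\"uhn, Lo, Osthus and Treglown~\cite{CKLOT} extended this to $\delta\ge n/2$. The authors of~\cite{KLO} also asked for an answer which is optimal for each individual graph, and proposed the following one.

\begin{conjecture}\label{con:KLO}
If $G$ has $n$ vertices and $\delta(G)\ge n/2$, then $\ham(G)=\reg(G)/2$.
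\end{conjecture}

For large $n$, this was proved in~\cite{KO2} when $\delta(G)\ge(2-\sqrt2+\eps)n$, and in~\cite{CKLOT} when $G$ is regular. Ferber, Krivelevich and Sudakov~\cite{FKS} proved it up to an error of $o(n)$ when $\delta(G)\ge(1/2+\eps)n$.

Below Dirac's threshold, regular subgraphs no longer determine $\ham(G)$. Small cuts and large independent sets give further obstructions, and these interact. Moreover, it is NP-complete to decide whether $\ham(G)\ge1$, even if $\delta(G)\ge(1/2-\eps)n$ (see e.g.~\cite{PS}). Nevertheless, one can ask the underlying question in general. \emph{Given an arbitrary dense graph or digraph $G$, how many edge-disjoint Hamilton cycles does it contain?}

A \emph{fractional packing} assigns non-negative weights to the Hamilton cycles of $G$ so that the cycles through each edge have total weight at most $1$. Let $\ham^*(G)$ be the largest total weight of a fractional packing. Clearly $\ham(G)\le\ham^*(G)$. Our first main result says that this bound is tight up to a constant whenever it is linear.

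\begin{thm}\label{thm:frac}
For every $\alpha>0$ there is a constant $C$ such that every graph or digraph $G$ on $n$ vertices with $\ham^*(G)\ge\alpha n$ satisfies
\[
\ham(G)\ge\ham^*(G)-C.
\]
In particular, $\ham(G)=\ham^*(G)-o(n)$ for all graphs and digraphs $G$ on $n$ vertices.
\end{thm}

By linear programming duality, this is a min--max theorem with bounded error. If $k\ge\alpha n$, then $G$ has $k-C$ edge-disjoint Hamilton cycles unless its edges can be given non-negative lengths, of total less than $k$, so that every Hamilton cycle has length at least $1$. Theorem~\ref{thm:frac} is a spanning analogue of the theorem of Haxell and R\"odl~\cite{HR}, by which the integer and fractional packing numbers of a fixed graph differ by $o(n^2)$. The constant $C$ has to depend on $\alpha$, and there are graphs with $\ham(G)=1$ and $\ham^*(G)$ arbitrarily large (see Proposition~\ref{prop:gap}).

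Our second main result is exact. It concerns \emph{Hamilton decompositions}, that is, partitions of the edge set into Hamilton cycles. We say that $G$ is \emph{regular of semidegree $k$} if it is a $2k$-regular graph, or a digraph with all in- and outdegrees equal to $k$. Given a partition $\cP$ of $V(G)$, the \emph{amalgamation} $G/\cP$ is obtained by contracting each class to a vertex, keeping all loops and parallel edges. An \emph{outline cycle} is a connected multigraph on $\cP$ in which each class $U$ has degree $2|U|$. (In the directed case, $U$ has in- and outdegree $|U|$.) Every Hamilton cycle contracts to an outline cycle. So if $G$ has a Hamilton decomposition, then $G/\cP$ decomposes into outline cycles. We prove that for dense $G$ the converse holds already for partitions of bounded size.

\begin{thm}\label{thm:outline}
For every $\alpha>0$ there is an integer $M$ with the following property. Let $G$ be a graph or digraph on $n\ge3$ vertices which is regular of semidegree $k\ge\alpha n$. Then $G$ has a Hamilton decomposition if and only if $G/\cP$ decomposes into outline cycles for every partition $\cP$ of $V(G)$ into at most $M$ classes. Moreover, it suffices to check one such partition, which can be found in polynomial time.
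\end{thm}

Thus whenever $\ham(G)\ge\alpha n$, its exact value is the largest semidegree of a regular spanning subgraph which passes this test. Both theorems have algorithmic consequences.

\begin{thm}\label{thm:alg}
For every $\alpha>0$ there are a constant $C$ and deterministic polynomial-time algorithms for the following tasks, where $G$ is a graph or digraph on $n$ vertices.
\begin{enumerate}
\item Given that $G$ is regular of semidegree at least $\alpha n$, decide whether $G$ has a Hamilton decomposition.
\item Given an integer $k\ge\alpha n$, correctly assert one of the statements $\ham(G)<k$ and $\ham(G)\ge k-C$.
\end{enumerate}
\end{thm}

Without the density assumption, (i) is NP-complete even for $4$-regular graphs~\cite{Per}.

The closest earlier result is the theorem of K\"uhn and Osthus~\cite{KO1} that dense regular robust outexpanders have Hamilton decompositions, which is also our main tool. Beyond expanders, particular structures have been treated by separate arguments. These include graphs close to two cliques or to a complete bipartite graph~\cite{CKLOT}, bipartite tournaments~\cite{Granet} and, approximately, tripartite tournaments~\cite{DLPPS}. Granet~\cite{Granet} observed that reversing one triangle in a balanced blow-up of a directed triangle destroys all Hamilton decompositions. This obstruction can be seen in an amalgamation with six vertices.

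Amalgamations and outlines were introduced by Hilton~\cite{Hilton}, who showed that for a complete graph every decomposition of an amalgamation into outline cycles lifts to a Hamilton decomposition. On the algorithmic side, Patel and Stroh~\cite{PS} showed how to detect a single almost spanning cycle in a dense regular graph. We do not evaluate $\ham^*$ for any particular class of graphs, so our results do not by themselves imply Conjecture~\ref{con:KLO}. We also do not know whether $\ham(G)$ can be computed exactly in polynomial time whenever it is linear.

\section{Notation}

Graphs and digraphs have no loops or parallel edges, but a digraph may contain both $uv$ and $vu$. Directed edges are called \emph{arcs}. Throughout, $V$ is a set of $n$ vertices and $\vec K$ is the complete digraph on $V$. Each vertex $v$ has a positive \emph{half} $v^+$ and a negative half $v^-$. For $U\subseteq V$ we define $U^+$ and $U^-$ accordingly, and put $U^\pm:=U^+\cup U^-$. We identify an arc $uv$ with the edge $u^+v^-$, so a digraph on $V$ is also a bipartite graph on $V^\pm$.

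A \emph{linear forest} $F$ is a set of arcs forming vertex-disjoint directed paths, and $V(F)$ is the set of ends of its arcs. All other vertices are \emph{isolated} and count as trivial paths of $F$. A half is \emph{free} if it lies on no arc of $F$, and \emph{covered} otherwise.

A \emph{weighting} assigns a number in $[0,1]$ to each arc of $\vec K$. It is a \emph{$k$-weighting} if every half has weighted degree $k$. We regard a digraph as a weighting with values $0$ and $1$. We regard a graph, possibly with edge weights in $[0,1]$, as the \emph{symmetric} weighting which splits the weight of each edge equally between its two orientations.

We write $a\ll b$ if $a$ is positive and sufficiently small in terms of $b$, and $a=b\pm c$ if $|a-b|\le c$. From Section~\ref{sec:frames} on, the smallest constant apart from $1/n$ is called $\eps$, and $o(1)$ denotes a quantity which tends to zero with $\eps$ when all larger constants are fixed. `With high probability' means with probability $1-o(1)$.

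\section{Proof outline and further notation}

\subsection{The additive error}
We begin with the examples announced in the introduction.

\begin{prop}\label{prop:gap}
For every $c$ there are $\alpha>0$ and arbitrarily large graphs $G$ with $\ham^*(G)\ge\alpha|G|$ and $\ham(G)\le\ham^*(G)-c$. There is also a graph $G$ with $\ham(G)=1$ and $\ham^*(G)\ge c$.
\end{prop}

\begin{proof}
Let $X$ be the point set of a projective plane of order $q\ge c+1$, and let $e_0$ be a further element. The textbook reduction from satisfiability to Hamiltonicity (see e.g.~\cite{FMPTW}) gives a graph $J$ with $X\cup\{e_0\}\subseteq E(J)$ such that the traces of its Hamilton cycles on $X\cup\{e_0\}$ are precisely the lines and $\{e_0\}$. For $k\ge0$, form a multigraph $J'$ by giving multiplicity $1$ to the edges in $X$, multiplicity $k$ to $e_0$, and multiplicity $k+q$ to all other edges. Any two lines meet, so $\ham(J')\le k+1$. Giving weight $k$ to $\{e_0\}$ and $q/(q^2+q+1)$ to each line shows that $\ham^*(J')\ge k+q$.

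Let $s:=\Delta(J')\ge2(k+q)$. Following Meredith~\cite{Mer}, replace each vertex by a copy of $K_{s,s+1}$, attaching its edges to distinct vertices of the larger class. The resulting graph $G$ has $O_q(k+1)$ vertices. A Hamilton cycle of $G$ uses exactly two edges leaving each copy, so $\ham(G)\le k+1$. Conversely, we can lift a Hamilton cycle of $J'$ by taking a random Hamilton path with the required ends in each copy. This uses each new edge with probability at most $2/s$, so $\ham^*(G)\ge k+q$. Now let $k$ be large, or let $k=0$.
\end{proof}

\subsection{Tools and proof overview}
A digraph on $n$ vertices is a \emph{robust $(\xi,\tau)$-outexpander} if, for every vertex set $S$ with $\tau n\le|S|\le(1-\tau)n$, at least $|S|+\xi n$ vertices have at least $\xi n$ inneighbours in $S$. The first assertion below is due to K\"uhn, Osthus and Treglown~\cite{KOT}, and the second to K\"uhn and Osthus~\cite{KO1}.

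\begin{thm}\label{thm:KO}
Suppose $1/n\ll\xi\le\tau\ll\alpha$. Let $D$ be a robust $(\xi,\tau)$-outexpander on $n$ vertices with all in- and outdegrees at least $\alpha n$. Then $D$ has a Hamilton cycle. If $D$ is regular, then it has a Hamilton decomposition.
\end{thm}

We also use Alon's bound on directed linear arboricity (\cite{Alon}, see also~\cite[Section~5.5]{AS}) and Haxell's bound on the strong chromatic number~\cite{Hax}.

\begin{thm}\label{thm:Alon}
If $1/d\ll\xi$, then every digraph with all in- and outdegrees at most $d$ decomposes into at most $(1+\xi)d$ linear forests.
\end{thm}

\begin{thm}\label{thm:Haxell}
Let the vertices of a graph of maximum degree at most $k/3$ be partitioned into sets of size at most $k$. Then the graph has a proper $k$-colouring in which no colour occurs twice in any of these sets.
\end{thm}

Consider a dense regular digraph as a bipartite graph on $V^\pm$. It falls into boundedly many well-connected \emph{blocks}, with few arcs between them. This is a version of the robust component structure of K\"uhn, Lo, Osthus and Staden~\cite{KLOS} (see~\cite{LPY} for digraphs). Most arcs are \emph{inner} arcs of a block. The others are \emph{heavy} if they belong to a class of at least $Kn$ similar arcs, and \emph{light} otherwise. We arrange that there are only $Ln$ light arcs, with $L$ much smaller than $K$.

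The point is that only the light arcs can cause an obstruction. In Section~\ref{sec:light} we show that a bounded amalgamation decides whether they can be distributed correctly among the Hamilton cycles. In Section~\ref{sec:heavy} we distribute the heavy arcs so that every cycle receives exactly the number it needs from each class. In Section~\ref{sec:inner} we add the inner arcs. There we steer the last unused arcs into small sets to which Theorem~\ref{thm:KO} applies. The idea of first dividing exceptional edges into balanced path systems, and of replacing paths by fictive edges, is taken from~\cite{CKLOT}. Finally, Section~\ref{sec:proofs} reduces undirected graphs and fractional packings to regular digraphs.

\subsection{Cut-dense graphs}
As in~\cite{CFS}, a graph with edge weights in $[0,1]$ is \emph{$\nu$-cut-dense} if every cut $(X,Y)$ has weight at least $\nu|X||Y|$. We will often use the following fact.
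\begin{enumerate}
\item[(S)] Let $\xi\ll\nu$. If a weighted graph on $s$ vertices has minimum degree at least $\nu s/4$, and every cut $(X,Y)$ has weight at least $\nu|X||Y|-\xi s^2$, then it is $\nu/8$-cut-dense.
\end{enumerate}
Indeed, the degree condition deals with cuts having a side of size at most $\nu s/8$, and the second condition with all others. So cut-density survives changes to a small proportion of the vertices and edges, provided the minimum degree stays large. By (S) and Chernoff's bound, keeping each edge of a large $\nu$-cut-dense graph with probability $\rho$ gives a $\rho\nu/8$-cut-dense graph with high probability. In the next lemma it is important that $\nu'$ does not depend on $p$.

\begin{lem}\label{lem:sample}
For every $\nu>0$ there is $\nu'>0$ such that the following holds whenever $1/s\ll p,\nu$. Let $B$ be a $\nu$-cut-dense graph on $s$ vertices, divided into singletons and pairs. Select each of these independently with probability $p$, and let $U$ be the set of selected vertices. With probability at least $1-\exp(-s^{1/4})$, the graph $B[U]$ is $\nu'$-cut-dense, $|U|=ps\pm s^{2/3}$, and every vertex $v$ of $B$ has $pd(v)\pm s^{2/3}$ neighbours in $U$.
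\end{lem}

\begin{proof}
The last two assertions follow from Hoeffding's inequality. Put $c:=\nu^3/16$ and $\ell:=\lceil1/c\rceil+1$. Fix a vertex $u$ and let $T_1$ be its neighbourhood, so $|T_1|\ge\nu s/2$. Obtain $T_{j+1}$ from $T_j$ by adding all vertices with at least $cs$ neighbours in $T_j$. If at least $\nu s/4$ vertices lie outside $T_j$, then at least $2cs^2$ edges leave $T_j$, and so at least $cs$ vertices are added. Otherwise all remaining vertices are added. Thus $T_\ell=V(B)$.

Let $a_t(u,v)$ be the number of walks of length $t$ from $u$ to $v$. By induction on $j$, we have $\sum_{t=1}^js^{1-t}a_t(u,v)\ge c^{j-1}$ for all $v\in T_j$. Let $a'_t(u,v)$ count those walks whose interior lies in $U$. Its mean is at least $p^{t-1}a_t(u,v)$. So by McDiarmid's inequality, with the required probability $\sum_{t=1}^\ell(ps)^{1-t}a'_t(u,v)\ge c^\ell/2$ for all $u,v$. Sum this over all $u\in X$ and $v\in Y$, where $(X,Y)$ is a cut of $B[U]$. Each edge lies on at most $2t|U|^{t-1}$ walks of length $t$ in $B[U]$, so $3\ell^2e(X,Y)\ge c^\ell|X||Y|/2$.
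\end{proof}

\begin{lem}\label{lem:close}
Suppose $1/s\ll\xi\ll\nu$. Let $B$ be a $\nu$-cut-dense bipartite graph with sides $X,Y$ of size $s$ and all degrees $d\pm\xi s$. Let $\phi\colon Y\to X$ be a bijection, viewed as a perfect matching. Then $B$ has a perfect matching which forms a single cycle together with $\phi$. If $B$ is regular and contains no edge of $\phi$, then $B$ decomposes into such matchings.
\end{lem}

\begin{proof}
Form a digraph on $X$ with an arc from $x$ to $\phi(y)$ for each edge $xy$ of $B$, omitting loops. Its in- and outdegrees are at least $\nu s$. Let $\xi\ll\tau\ll\nu$. By Theorem~\ref{thm:KO}, it suffices to show that this digraph is a robust $(\xi,\tau)$-outexpander. Let $S\subseteq X$ with $\tau s\le|S|\le(1-\tau)s$, and let $T$ be the set of vertices of $Y$ with at least $2\xi s$ neighbours in $S$. Then $e(S,Y\setminus T)\le2\xi s^2$. If $|T|<|S|+\xi s$, then also
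\[
e(X\setminus S,T)\le(d+\xi s)|T|-(d-\xi s)|S|+2\xi s^2\le5\xi s^2.
\]
So fewer than $\nu\tau^2s^2$ edges leave $S\cup T$, a contradiction.
\end{proof}

\begin{lem}\label{lem:acyclic}
An acyclic digraph on $s$ vertices in which $|d^+(v)-d^-(v)|\le\xi s$ for all $v$ has at most $2\sqrt\xi s^2$ arcs.
\end{lem}

\begin{proof}
Number the vertices so that all arcs go forwards. The total length of the arcs is $\sum_jj(d^-(j)-d^+(j))\le\xi s^3$. So at most $\sqrt\xi s^2$ arcs have length greater than $\sqrt\xi s$, and at most $\sqrt\xi s^2$ arcs do not.
\end{proof}

\subsection{Frames}\label{sec:frames}
From now on $k\ge\alpha n$ is an integer and
\begin{equation}\label{eq:hier}
1/n\ll\eps\ll1/K\ll1/L_1\ll1/L\ll\delta\ll\nu\ll\alpha.
\end{equation}
We write $O(1)$ for a quantity bounded in terms of $L_1$. Such a quantity is much smaller than $K$.

\begin{defn}
Let $Z\subseteq V_0\subseteq V$, and let $(V\setminus Z)^\pm$ be partitioned into $m\le4/\alpha$ \emph{blocks}. Partition $V\setminus Z$ into \emph{cells} according to the block of $v^+$, the block of $v^-$, and whether $v\in V_0$. An ordered pair $(U,U')$ of cells, possibly equal, is \emph{inner} if $U^+$ and $U'^-$ lie in the same block and $U\cup U'\not\subseteq V_0$. Let some of the other pairs be declared \emph{heavy}. An arc of $\vec K$ from $U$ to $U'$ is inner or heavy if $(U,U')$ is. All other arcs, including all arcs meeting $Z$, are \emph{light}. These data form a \emph{frame} for a weighting if the following hold.
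\begin{enumerate}
\item[(F1)] Each block has size at least $\alpha n/2$, and its inner arcs form a $\nu$-cut-dense weighted graph on it.
\item[(F2)] $|V_0|\le\eps n$, and the non-inner arcs at each vertex outside $V_0$ have weight at most $\eps n$.
\item[(F3)] Each cell has size at least $K$, and each cell outside $V_0$ has size at least $\nu n$. Each block contains equally many positive and negative halves of vertices outside $V_0$.
\item[(F4)] $|Z|\le L$. The light arcs have total weight at most $Ln$, and weight at most $\delta n$ at each vertex outside $Z$.
\item[(F5)] Each heavy pair has weight at least $Kn$.
\end{enumerate}
The frame is \emph{symmetric} if interchanging $v^+$ and $v^-$ for all $v$ maps blocks to blocks, and the reverse of every heavy pair is heavy.
\end{defn}

Frames of graphs are always taken to be symmetric. There are at most $r:=4\lceil4/\alpha\rceil^4$ pairs of cells. A modified weighting \emph{keeps the frame} if (F1)--(F5) still hold after the parameters are changed by absolute constant factors. This does not affect~\eqref{eq:hier}, and we do not rename the parameters.

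\begin{lem}\label{lem:frame}
Fix $\alpha$ and the functions implicit in~\eqref{eq:hier}. There is a finite list of choices of the constants in~\eqref{eq:hier} such that, for large $n$, every $k$-weighting $w$ has a frame for one of these choices. The frame is symmetric if $w$ is, and it can be found in polynomial time if $w$ is rational.
\end{lem}

\begin{proof}
Call a partition of $V^\pm$ \emph{$(m,\eta)$-sparse} if it has $m$ parts, each of size at least $k/2$, and the weight between the parts is at most $\eta n^2$. Then $m\le4/\alpha$. A part of size $s$ spans weight at least $(ks-\eta n^2)/2$ and at most $s^2/4$. So if $\eta\ll\alpha$, then all parts in fact have size at least $3k/2$.

Choose $1/q\ll\eta_1\ll\dots\ll\eta_{\lfloor4/\alpha\rfloor+1}\ll\alpha$. We use exhaustive sampling, as in~\cite{AKK}. Any $m$ sequences of $q$ halves define a \emph{candidate} partition, in which each half is assigned to the sequence to which it sends most weight. Suppose that there is an $(m,\eta_m^3)$-sparse partition, and draw the sequences at random from its parts. All but $2\eta_m^2n$ halves send weight at most $\eta_mn$ out of their part, and each of these is misplaced with probability at most $\eta_m^2$. Hence some candidate is $(m,\eta_m)$-sparse. Now take an $(m,\eta_m)$-sparse candidate with $m$ maximal, and put $\gamma:=\eta_{m+1}^3$. Then no partition is $(m+1,\gamma)$-sparse.

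We can improve any $(m,\gamma/2)$-sparse partition as follows. While some half sends weight less than $k/2m$ into its own part, move it to the part to which it sends most weight. Each move reduces the weight between the parts by at least $k/2m$, and the parts stay large by the first paragraph. In the end, all parts are $\gamma/2$-cut-dense. Indeed, let $X$ be the smaller side of a cut of a part. If $|X|\le k/4m$, then the cut has weight at least $|X|k/4m$. If $k/4m\le|X|\le k/2$, then it has weight at least $|X|k/2-\gamma n^2/2$. If $|X|\ge k/2$, then it has weight at least $\gamma n^2/2$, since no partition is $(m+1,\gamma)$-sparse. Apply this improvement to our candidate.

If $w$ is symmetric, then the mirror image of the resulting partition is also $(m,\eta_m)$-sparse with cut-dense parts. So each part of either partition lies, up to $\sqrt{\eta_m}n$ elements, within a part of the other. Hence there is an involution $\pi$ of the parts such that the mirror image of each part $W$ differs from $\pi(W)$ in at most $2\sqrt{\eta_m}n$ elements. Whenever $v^+\in W$, reassign $v^-$ to $\pi(W)$. This gives a symmetric $(m,\eta_m^{1/3})$-sparse partition. Improve it again, now moving the two halves of a vertex simultaneously so as to preserve the symmetry.

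Divide $V$ into at most $m^2$ \emph{types} according to the parts containing $v^-$ and $v^+$. Among $m^2+1$ disjoint intervals, one contains the size of no type. So we can choose $\eta_m\ll\eps\ll\nu\ll\gamma$ from a finite list such that each type has size at most $\eps^2n$ or at least $2\nu n$. Put into $V_0$ the small types, and all vertices at which the arcs between different parts have weight more than $\eps n/2$. Represent each remaining vertex $v$ by an arc from the part of $v^-$ to the part of $v^+$. Since $w$ is a $k$-weighting, in- and outdegrees in this multidigraph differ by at most $(m^2+2)\eps^2n$. Remove directed cycles, including loops, as long as possible. At most $m^2(m^2+2)\eps^2n$ arcs remain, and we add the corresponding vertices to $V_0$.

Define cells and inner pairs provisionally with $Z=\emptyset$, and fix $\delta\ll\nu$. Consider the sizes of the cells, and the weights of the non-inner pairs divided by $n$. As before, we can choose
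\[
1/K\ll1/L_1\ll1/L\ll1/L_0\ll\delta
\]
so that none of these numbers lies strictly between $L_0$ and $2K$. Here $K$ is bounded in terms of $\nu$, so $\eps\ll1/K$. Declare the non-inner pairs of weight at least $2Kn$ heavy. Let $Z$ consist of the cells of size at most $L_0$, and of all vertices at which the non-inner, non-heavy pairs have weight more than $\delta n/2$. Then $Z\subseteq V_0$ and $|Z|\le5rL_0/\delta$. Removing $Z^\pm$ from the parts gives the blocks. Now (F1) follows from (S), and (F2)--(F5) hold by construction.
\end{proof}

\subsection{Admissible sets}
For each heavy pair $(U,U')$, join the block containing $U^+$ to the block containing $U'^-$. The union of the blocks in a component of the resulting multigraph is a \emph{region}. Thus every inner or heavy arc lies within a region.

Let $\cQ$ be the set of blocks or the set of regions. A set $F$ of arcs is \emph{block-admissible}, respectively \emph{region-admissible}, if it is contained in a Hamilton cycle of $\vec K$ each of whose other arcs lies within a member of $\cQ$. Suppose that $F$ is a linear forest covering $Z^\pm$. Define a multidigraph $Q(F)$ on $\cQ$ by taking, for each path of $F$ from $u$ to $v$ (possibly trivial), an arc from the member containing $u^-$ to the member containing $v^+$. Then $F$ is admissible if and only if $Q(F)$ has an Euler tour. Equivalently,
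\begin{enumerate}
\item[(A1)] each member of $\cQ$ contains equally many free positive and free negative halves, and
\item[(A2)] all arcs of $Q(F)$ lie in one component.
\end{enumerate}

\begin{lem}\label{lem:local}
Let $F$ be an admissible linear forest with an isolated vertex $v$. Obtain $F'$ by either
\begin{enumerate}
\item adding an arc at $v$ which joins two free halves in the same member of $\cQ$, or
\item moving one end of an arc of $F$ to $v$, from a vertex in the same cell as $v$.
\end{enumerate}
If the cell of $v$ contains an isolated vertex of $F'$, then $F'$ is an admissible linear forest.
\end{lem}

\begin{proof}
Clearly $F'$ is a linear forest satisfying (A1). Let $bc$ be the arc of $Q(F)$ given by $v$. In (i), this arc is concatenated with another one. In (ii), either $Q(F)$ does not change, or $bc$ and some arc $ad$ are replaced by $ac$ and $bd$. Since a copy of $bc$ remains, (A2) is preserved.
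\end{proof}

A \emph{skeleton} is a region-admissible set of at most $L_1$ light arcs of $\vec K$. It may be empty. The following lemma is proved in Sections~\ref{sec:heavy} and~\ref{sec:inner}.

\begin{lem}\label{lem:key}
Let $D$ be a digraph which is regular of semidegree $k$ and has a frame. If the light arcs of $D$ can be partitioned into $k$ skeletons, then $D$ has a Hamilton decomposition.
\end{lem}

\section{The light edges}\label{sec:light}

Fix a frame of some $k$-weighting. A \emph{packet} is a non-empty linear forest of at most $2m$ light arcs of $\vec K$ which avoids $Z$ and covers equally many positive and negative halves in each region.

\begin{lem}\label{lem:split}
The light arcs of any Hamilton cycle of $\vec K$ can be partitioned into a skeleton and some packets.
\end{lem}

\begin{proof}
These arcs form a region-admissible set. So it suffices to show that from a region-admissible set $F$ of more than $L_1$ light arcs we can remove a packet without destroying admissibility. Let $C$ be a Hamilton cycle which shows that $F$ is admissible.

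Only light arcs leave a region. So by (F4), the numbers of positive and negative halves in a region differ by at most $L/\alpha$. Hence the arcs of $F$ avoiding $Z$ induce a multidigraph on the regions in which in- and outdegrees differ by at most $L/\alpha+2L$. It decomposes into directed cycles, possibly loops, and at most $m(L/\alpha+2L)$ paths. As $|F|>L_1$, some cycle $\Omega_1\dots\Omega_j$ occurs more than $m$ times. Say that an arc of $F$ has \emph{kind} $i$ if it goes from $\Omega_i$ to $\Omega_{i+1}$, with indices modulo $j$.

Walk once along $C$. Whenever some kind not yet selected has occurred twice since the last selection, select these two arcs. Each selection passes over at most one arc of every kind not yet selected. So we select two arcs of each kind, and no selected arc lies between the two. The selected arcs form a packet, and deleting them from $F$ leaves a linear forest $F'$ satisfying (A1). The segment of $C$ between the two selected arcs of kind $i$ gives a trail from $\Omega_{i+1}$ to $\Omega_i$ in $Q(F')$. So any two paths of $F'$ which are consecutive on $C$ give arcs in the same component of $Q(F')$, and (A2) holds.
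\end{proof}

The next lemma converts skeletons and packets in $\vec K$ into edge-disjoint skeletons in a given graph. If $G$ is a graph, then we ignore orientations when counting edges, and we regard a set of edges as a skeleton or packet if it can be oriented to become one.

\begin{lem}\label{lem:kernel}
Let $G$ be a graph or digraph, not necessarily regular, which has the given frame. Let $\Gamma$ be its set of light edges. From $\Gamma$ one can compute in polynomial time a partition $\cP$ of $V$ into $O(1)$ classes, each a singleton or a subset of a cell, with the following property. Suppose that a family of $k'\ge k/2$ skeletons, some packets and $c$ single arcs has in total the same number of edges as $\Gamma$ between every two (possibly equal) classes of $\cP$. Then all but $c$ edges of $\Gamma$ can be partitioned into $k'$ skeletons.
\end{lem}

\begin{proof}
A \emph{bundle} is the set of edges of $\Gamma$ belonging to a pair of cells, where pairs are ordered if $G$ is a digraph. For a bundle $E$, choose a set $T_E$ of at most $2L_1$ vertices for which $\mu(E):=|E-T_E|$ is minimal. Here $E-T$ is the set of edges of $E$ avoiding $T$. Put $\lambda:=100rL_1$. Let $Z_1$ consist of $Z$, all sets $T_E$, and for each $E$ the at most $2\lambda$ vertices of degree greater than $\mu(E)/\lambda$ in $E-T_E$. While there is a bundle with $E-Z_1\ne\emptyset$ and $\mu(E)<\lambda|Z_1|$, add all ends of edges of $E-T_E$ to $Z_1$. This happens at most once for each bundle. So in the end $|Z_1|=O(1)$, and
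\begin{equation}\label{eq:mu}
|Z_1|\le\mu(E)/\lambda\quad\text{and}\quad\Delta(E-Z_1)\le\mu(E)/\lambda\qquad\text{whenever }E-Z_1\ne\emptyset.
\end{equation}

Group the edges of $\Gamma$ with exactly one end in $Z_1$ into \emph{stars}, according to this end, the cell of the other end, and (for digraphs) their direction. An edge has \emph{level} $0$ if it lies inside $Z_1$ or in a star with fewer than $\lambda|Z_1|$ edges. The edges of the other stars have level $1$. List the bundles as $E_2,E_3,\dots$ in increasing order of $\mu$, and give level $\ell$ to the edges of $E_\ell-Z_1$. Let $Z_2$ consist of $Z_1$ and the ends of all edges of level $0$. Let $\cP$ consist of the singletons of $Z_2$ and the sets $U\setminus Z_2$ for all cells $U$.

An end of an edge is \emph{pinned} if it lies in $Z_1$ or the edge has level $0$. A \emph{model} of a set $A\subseteq\Gamma$ is a skeleton, packet or single arc, together with a bijection from its arcs to $A$ which matches ends to ends (and tails to tails for digraphs). We require that each pinned end coincides with its counterpart, and that each other end lies in the same cell as its counterpart. By hypothesis, $\Gamma$ can be partitioned into sets whose models are the members of the given family.

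A \emph{clash} is a pair of edges in the same set which share a vertex outside $Z_1$ and are not both of level $0$. Its level is the larger of their levels. Consider all partitions of $\Gamma$ into sets modelled by $k'$ skeletons, some packets and $c$ single arcs. Choose one which minimises the number of clashes of level $1$, subject to this the number of clashes of level $2$, and so on. We claim that it has no clash. Otherwise, let $e\in A$ be an edge of level $\ell$ in a clash of level $\ell$. We will exchange $e$ with an edge $f$ of another set $A'$.

\step{Case 1: $\ell=1$.} Let $v$ be the end of $e$ outside $Z_1$. At most $2|Z_1|$ sets contain an edge of level at most $1$ at $v$. The star of $e$ has more than $2|Z_1|L_1+2L_1$ edges. So it contains an edge $f$ which lies in none of these sets and whose end outside $Z_1$ is not in $V(A)$. After the exchange, both sets still have their old models.

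\step{Case 2: $\ell\ge2$.} Let $E:=E_\ell$. By~\eqref{eq:mu}, at most $(4+2r)\mu(E)/\lambda$ edges of level at most $\ell$ meet $e$. The sets containing them have fewer than $\mu(E)$ edges in total. At least $\mu(E)$ edges of $E$ avoid $V(A)$, so one of them, $f$ say, lies in none of these sets. After the exchange, $A'$ still has its old model, since $e$ has no pinned end. In the model of $A$, first move the counterparts of all unpinned ends to distinct isolated vertices off $f$. The model then avoids $f$, and we move the two ends of the counterpart of $e$ to those of $f$. All moves are made within cells. They preserve skeletons by Lemma~\ref{lem:local}(ii) and (F3), and they clearly preserve packets.

\medskip
In both cases, after the exchange $f$ is in no clash and $e$ is in no clash of level at most $\ell$. This contradicts our choice and proves the claim. So in each set $A$, no other edge meets an unpinned end. Move the counterparts of the unpinned ends first to distinct isolated vertices outside $V(A)$, and then to their positions in $A$. This turns the model into $A$. Thus $\Gamma$ itself is partitioned into $k'$ skeletons, some packets and $c$ single edges.

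Finally, we add the packets to the skeletons one at a time. By (F4), a packet shares a vertex with at most $4m\delta n$ of the current skeletons, and at most $k/10$ of them have more than $10L/\alpha$ arcs. Add the packet to any other skeleton $F$. This preserves (A1) and the bound on the size. Every cell retains an isolated vertex, so a copy of every arc of $Q(F)$ survives. These arcs connect all regions, so (A2) is preserved too.
\end{proof}

\section{The heavy edges}\label{sec:heavy}

In this section and the next, $D$ is as in Lemma~\ref{lem:key} and $F_1,\dots,F_k$ are the given skeletons. We call $1,\dots,k$ \emph{colours}, and to give an arc colour $i$ means to add it to $F_i$. A \emph{class} is the set of arcs of $D$ belonging to a heavy pair. The sets $S_i$ in the following lemma will be needed in Section~\ref{sec:inner}.

\begin{lem}\label{lem:heavy}
Suppose $1/K\ll\sigma\ll1/L_1$. For each colour $i$, let $S_i\subseteq V\setminus(V_0\cup V(F_i))$ be a set of at most $\sigma n$ vertices which meets at most $\sigma|E|$ arcs of each class $E$. Suppose that at most $\sigma n$ of these sets are non-empty. Then we can colour the heavy arcs, and the inner arcs meeting $V_0$, so that each $F_i$ becomes a block-admissible linear forest with $o(n)$ arcs which covers $V_0^\pm$ and avoids $S_i$.
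\end{lem}

\begin{proof}
Choose constants with $\sigma\ll\theta\ll1/L_3\ll1/L_2\ll1/L_1$.

\step{Step 1: the targets.} Suppose that colour $i$ is to receive $c_i^E$ arcs of each class $E$. Condition (A1) for the blocks says that $(c_i^E)_E$ is a flow with prescribed demands in the multigraph which defines the regions. The demands sum to zero on each region, as $F_i$ is region-admissible. Fix a spanning tree in each component. For each class $E$ outside these trees, choose integers $c_i^E=|E|/k\pm1$ with sum $|E|$. The demands then determine unique integers $c_i^E$ for the other classes. Since $D$ is regular, $(|E|/k)_E$ is a flow for the average of the $k$ demand vectors. So by uniqueness, all classes satisfy
\begin{equation}\label{eq:target}
\sum_ic_i^E=|E|\qquad\text{and}\qquad c_i^E=|E|/k\pm L_2.
\end{equation}

\step{Step 2: reserved arcs.} If exactly one of the two cells of a class lies in $V_0$, then the class is a union of stars, each centred at a half in $V_0^\pm$. In each such star with more than $2\theta n$ arcs, call all but $\lceil\theta n\rceil$ of the arcs \emph{thick}. All other heavy arcs are \emph{thin}. Write $E'$ and $E''$ for the sets of thin and thick arcs in $E$, and $d_E(h)$ for the number of arcs of $E''$ with centre $h$. Then $|E'|\ge\theta|E|$, and by (F2) each vertex meets at most $3r\theta n$ thin arcs. Call $E$ \emph{large} if $|E''|\ge L_2n$, and put
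\[
\omega(v):=\sum_{E\text{ large}}\frac{d_E(v^+)+d_E(v^-)}{|E''|}.
\]
Put $\omega(uv):=\omega(u)+\omega(v)$, and extend $\omega$ additively to sets. Then $\omega(v)\le r/L_2$, $\omega(V)\le r$ and $\sum_E\omega(E')\le3r^2\theta n$.

By repeating the edges of an expander of bounded degree, we obtain a regular multigraph $\Lambda$ on the colours, of degree at most $L_3^2$, in which at least $L_3|I|$ edges leave each set $I$ of at most $k/2$ colours. Start with $T_i:=V(F_i)$, and make the following choices in turn.
\begin{itemize}
\item For each edge $ij$ of $\Lambda$ and each class, reserve two thin arcs. Colour one with $i$ and one with $j$, and add the ends of both to $T_i$ and to $T_j$.
\item For each colour $i$ and each class, reserve one more thin arc. Colour it with $i$ and add its ends to $T_i$.
\item For each colour $i$ and each cell in $V_0$, add one vertex of this cell to $T_i$. Use no vertex more than $\theta n$ times in this way.
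\end{itemize}
We require each vertex $v$ added to $T_i$ to lie outside $S_i$ and outside the current set $T_i$, and to satisfy $\omega(v)\le\sqrt\theta$. We always have $|T_i|\le\theta^{-1/4}$, and at most $r/\sqrt\theta$ vertices violate the last condition. So at each step, at most $2\sigma|E|+n/\theta$ of the at least $\theta|E|\ge\theta Kn$ thin arcs of $E$ are used or excluded. Similarly, fewer than $K$ vertices of a cell in $V_0$ are excluded. Hence the choices can be made greedily.

In the end $\omega(T_i)\le\delta/2$. Each vertex outside $Z$ lies in at most $2\delta n$ sets $T_i$, and by (F2) each vertex outside $V_0$ lies in $o(n)$ of them. All colours have received the same number of arcs from each class. Remove the reserved arcs from $E'$. We still have $|E'|\ge\theta|E|/2$.

\step{Step 3: thin arcs.} We partition the remaining thin arcs into sets $M_1,\dots,M_k$ such that $M_i$ consists of vertex-disjoint arcs avoiding $S_i\cup T_i$, has $|E'|/k\pm2$ arcs in each class $E$, and satisfies $\omega(M_i)\le\delta/2$.

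First consider in turn the colours with $S_i\ne\emptyset$. Go through the classes in increasing order of $|E'|$. From each, greedily choose $\lfloor|E'|/k\rfloor$ arcs $e$ with $\omega(e)\le2\omega(E')/|E'|$. At least half of the arcs in $E'$ satisfy this bound. The number of arcs of $E'$ which are already used, or which meet $S_i$, $T_i$ or an earlier arc of $M_i$, is at most
\[
\sigma n|E'|/k+\sigma|E|+(\theta^{-1/4}+2r|E'|/k)\cdot3r\theta n<|E'|/2.
\]
So the choice is possible, and $\omega(M_i)\le6r^2\theta n/k$.

Let $k_0\ge k-\sigma n$ be the number of other colours. Sort the remaining thin arcs of each class in decreasing order of $\omega$, and cut this list into consecutive sets of size $k_0$, the last possibly smaller. Take the $k_0$ colours as one more set. Join two arcs if they share a vertex, and join a colour $i$ to the arcs meeting $T_i$. This graph has maximum degree at most $5\delta n$, so Theorem~\ref{thm:Haxell} applies. Let $M_i$ be the set of arcs in the same independent set as $i$. It has the required number of arcs in each class. By the sorting,
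\[
\omega(M_i)\le\sum_E\big(2r/L_2+\omega(E')/k_0\big)\le\delta/2.
\]
Give colour $i$ to the arcs of $M_i$.

\step{Step 4: thick arcs.} Call a colour $i$ \emph{available} at a centre $h$ if the vertex of $h$ lies outside $T_i\cup V(M_i)$. At most $3\delta n$ colours are unavailable at $h$. We first find reals $y(h,E,i)$, vanishing when $i$ is unavailable at $h$, such that
\[
0\le y(h,E,i)\le(1+\sqrt\delta)\,d_E(h)/k,\qquad\sum_iy(h,E,i)=d_E(h),
\]
and $\sum_hy(h,E,i)=|E''|/k$ whenever $E$ is large. If $E$ is not large, spread $d_E(h)$ evenly over the available colours. If $E$ is large, consider a set of centres carrying a proportion $a$ of $E''$, and a set containing a proportion $b$ of the colours. By the max-flow min-cut theorem, we need the capacity between them to be at least $(a+b-1)|E''|$. We may assume that $a+b>1$, so $\min\{a,b\}\le2ab$. Since $\omega(T_i\cup V(M_i))\le\delta$, the capacity is at least
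\[
(1+\sqrt\delta)\big(ab-\min\{3\delta a/\alpha,\delta b\}\big)|E''|\ge ab|E''|\ge(a+b-1)|E''|,
\]
as required. By (F1), each centre lies on at least $\nu^2n$ inner arcs. Hence $\sum_Ey(h,E,i)\le1$.

Next we round $y$ by the method of Beck and Fiala~\cite{BF}. For each $h$, view $y(h,\cdot,\cdot)$ as a matrix with one column for each available colour. Add a row to make all column sums equal to $1$. This matrix has at most $r+1$ rows, and all row sums are integers. Suppose that it has $f>0$ fractional entries. They form a bipartite graph between rows and columns with no vertex of degree $1$, and so with at most $f/2+r+1$ non-isolated vertices. Thus the perturbations of these entries which preserve all row and column sums form a space of dimension at least $\max\{1,f/2-r\}\ge f/(2r+2)$.

The sum of these dimensions over all $h$ exceeds the number of sums $\sum_hy(h,E,i)$ having more than $2r+2$ fractional terms. So some non-zero perturbation preserves all those sums too. Apply it until another entry becomes integral, and repeat. In the end all entries are $0$ or $1$, and each sum $\sum_hy(h,E,i)$ has changed by at most $2r+2$.

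Now consider each thick star in turn, with centre $h$ in class $E$ say. Its $d_E(h)\ge\theta n-1$ arcs have to be matched to the $d_E(h)$ colours with $y(h,E,i)=1$. We allow an arc to receive colour $i$ if its end outside $V_0$ does not lie in $S_i\cup T_i$ or on an arc already coloured $i$. By (F2) there are $o(n^2)$ heavy arcs, so each colour is used $o(n)$ times. Hence each colour excludes at most $2\sigma n$ arcs. By (F2) again, each arc excludes at most $2\sigma n$ colours. So Hall's theorem gives the matching.

\step{Step 5: meeting the targets.} By~\eqref{eq:target}, the number of arcs of class $E$ and colour $i$ now differs from $c_i^E$ by at most $L_3$, and for each $E$ these differences sum to zero. By the choice of $\Lambda$, they can be cancelled by an integer flow in $\Lambda$ with unit capacities. Realise this flow by recolouring the arcs reserved for the edges of $\Lambda$. Each $F_i$ now consists of the original skeleton and of further disjoint paths with at most two arcs. It satisfies (A1) for the blocks.

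Moreover, $F_i$ has an isolated vertex in every cell, and a path consisting of a single arc from every class. These show that the blocks of each region lie in one component of $Q(F_i)$. The paths of the skeleton, including the trivial ones, connect the regions. So $F_i$ is block-admissible.

\step{Step 6: inner arcs meeting $V_0$.} Consider each half $h\in(V_0\setminus Z)^\pm$ in turn. Its uncoloured arcs are its inner arcs, and their other ends lie outside $V_0$. Their number is at least $\nu^2n$ and equals the number of colours in which $h$ is free. As in Step~4, match the arcs to these colours so that the other end of the arc receiving colour $i$ is isolated in $F_i$ and lies outside $S_i$. Each colour, and each vertex outside $V_0$, gains at most $2\eps n$ arcs. Admissibility is preserved by Lemma~\ref{lem:local}(i) and (F3).
\end{proof}

\section{The inner edges}\label{sec:inner}

We first note how to complete a single Hamilton cycle.

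\begin{lem}\label{lem:complete}
Let $F$ be a block-admissible linear forest and let $B$ be a digraph. Suppose that, for each block, the graph induced by $B$ on its free halves satisfies the hypotheses of Lemma~\ref{lem:close}. Then $F$ can be extended to a Hamilton cycle by arcs of $B$.
\end{lem}

\begin{proof}
Take a Hamilton cycle which shows that $F$ is admissible. For each block in turn, delete the arcs of the cycle which lie in this block and not in $F$. The remaining paths define a bijection $\phi$ from the free negative halves to the free positive halves of the block. Rejoin the paths using Lemma~\ref{lem:close}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Choose constants with
\[
1/K\ll p\ll\rho\ll1/N\ll\sigma\ll1/L_1,
\]
and put $t:=\lfloor2\rho k/(N+1)\rfloor$.

\step{Step 1: groups and special colours.} For each block $W$, let $W^*:=W\setminus V_0^\pm$. By (F3), its two sides have equal size. Independently and uniformly at random, partition its positive side into $X_0,\dots,X_N$ and its negative side into $Y_0,\dots,Y_N$. Here all sets with non-zero index have a common size $s=s(W)$, and $s\le|X_0|=|Y_0|\le s+N$. Conditioning on the sizes costs only a polynomial factor in Lemma~\ref{lem:sample}. So with high probability, every graph $D[X_a\cup Y_b]$ with $0\le a,b\le N$ is $\nu'$-cut-dense for some $\nu'=\nu'(\nu)$, and has all degrees $k/(N+1)\pm o(n)$.

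A \emph{group} is a triple $g=(W,a,b)$ with $1\le a,b\le N$. Put $X^g:=X_0\cup X_a$ and $Y^g:=Y_0\cup Y_b$, and say that these halves belong to $g$. Let $S^g$ be the set of vertices having a half in $g$. For a class $E$, sum the degrees in $E$ of the vertices of all halves in $g$. This sum has mean at most $10|E|/N$, and by (F2) variance at most $4\eps n|E|$. So by Chebyshev's inequality, with high probability each $S^g$ meets at most $\sigma|E|$ arcs of each class $E$. Similarly, each $S^g$ meets at most $k/2$ light arcs. Also with high probability, for each $g$ there is a vertex $v$ with $v^-\in Y^g$ and $v^+\notin X^g$. Fix partitions with all these properties.

For each group $g$, choose $t$ colours whose skeletons avoid $S^g$, using disjoint sets of colours for different groups. Call these colours \emph{special}, and put $S_i:=S^g$ for each of them. Call the other $k'$ colours \emph{ordinary}, and put $S_i:=\emptyset$ for these. Apply Lemma~\ref{lem:heavy}. Every uncoloured arc now lies within some $W^*$.

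For each group $g$, fix a bijection $\phi_g\colon Y^g\to X^g$ such that $\phi_g(v^-)=v^+$ whenever both halves of $v$ belong to $g$. The arcs of $D$ which are edges of some $\phi_g$ form a digraph of bounded degree. Greedily give each of them an ordinary colour in which both its ends are isolated, using each colour at most $\sqrt n$ times. This preserves admissibility by Lemma~\ref{lem:local}(i). Each vertex outside $V_0$ now meets $o(n)$ coloured arcs.

\step{Step 2: the reservoir.} Choose disjoint random sets $R_g$ of uncoloured arcs, where each uncoloured arc between $X^g$ and $Y^g$ lies in $R_g$ with probability $\rho$, and different arcs are treated independently. Let $R:=\bigcup_gR_g$. Each uncoloured arc lies in $R$ with probability at least $\rho$, so we can also choose $R^*\subseteq R$ containing each uncoloured arc independently with probability $\rho$. With high probability the following hold for some $c=c(\rho,\nu)>0$.
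\begin{enumerate}
\item[(R1)] For $g=(W,a,b)$, each of the four graphs induced by $R_g$ between $X_0$ or $X_a$ and $Y_0$ or $Y_b$ is $c$-cut-dense, with all degrees $t/2\pm o(n)$.
\item[(R2)] Each $R^*[W^*]$ is $c$-cut-dense, with all degrees $\rho k\pm o(n)$.
\end{enumerate}

\step{Step 3: preparing the special colours.} Consider each special colour $i$ in turn, and let $g$ be its group. List the pairs of $\phi_g$ as $\phi_g(u_j^-)=v_j^+$ for $1\le j\le q$, where $u_q\ne v_q$. We will extend $F_i$, by uncoloured arcs outside $R$, to a linear forest which consists precisely of a path from $u_j$ to $v_j$ for each $j$. In particular, these paths will cover $V$.

First, for each $j<q$ in turn, we find a path $P_j$ from $u_j$ to $v_j$ of length at most $1/\sigma+1$. If $u_j=v_j$, then $P_j$ is trivial. Otherwise, take the digraph of uncoloured arcs outside $R$. Delete $V(F_i)$, the earlier paths and $S^g\setminus\{u_j,v_j\}$. This removes at most $\sigma n$ vertices, and all in- and outdegrees in the remaining digraph are $k\pm2\sigma n$. Choose $1\le d\le1/\sigma$ such that at most $\sigma n$ vertices have distance $d+1$ from $u_j$. Let $A$ be the set of vertices at distance at most $d$ from $u_j$. At most $\sigma n^2$ arcs leave $A$, and so at most $5\sigma n^2$ arcs enter $A$.

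By (F1), the set $A^\pm$ therefore contains either at most $\sqrt\sigma n$ or all but at most $\sqrt\sigma n$ halves of each block. In the second case call the block \emph{full}. By (F3), if one half of a vertex outside $V_0$ lies in a full block, then so does the other. The block of $u_j^+$ is full, as $A$ contains the outneighbours of $u_j$. Hence the block containing $u_j^-$ and $v_j^+$ is full, and so is the block of $v_j^-$. Thus $v_j$ has an inneighbour in $A$, which gives $P_j$.

Now add to $F_i$ the path $v_qP_1P_2\dots P_{q-1}u_q$. Its arcs $v_qu_1,v_1u_2,\dots,v_{q-1}u_q$ are fictive, that is, they are merely arcs of $\vec K$. All arcs of this path lie within blocks, so the result is block-admissible by Lemma~\ref{lem:local}(i). On the free halves of each block, the uncoloured arcs outside $R$ form a $\nu/8$-cut-dense graph with degrees $k\pm2\sigma n$. So Lemma~\ref{lem:complete} gives a Hamilton cycle. Deleting the fictive arcs leaves the desired forest. Its free halves are exactly those belonging to $g$.

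\step{Step 4: completing the ordinary colours.} The number of uncoloured arcs at a half equals the number of colours in which it is free. For a half outside $V_0^\pm$ which belongs to $\ell$ groups, this number is $k'+\ell t-o(n)$. So by (R1), the uncoloured arcs outside $R$ form a digraph on $V\setminus V_0$ with all in- and outdegrees $k'\pm o(n)$. By Theorem~\ref{thm:Alon}, it contains $k'$ arc-disjoint linear forests such that each of its halves is free in only $o(n)$ of them. Assign these forests to the ordinary colours by a random bijection, and let $J_i$ be the forest assigned to $i$.

Let $A_i$ consist of $V(F_i)$ and one isolated vertex from each cell outside $V_0$. We choose these sets in advance, so that each vertex outside $V_0$ lies in $o(n)$ of them. Delete from $J_i$ all arcs meeting $A_i$. The expected number of deleted arcs at any half is $o(n)$. By Azuma's inequality for random permutations, we may assume that $o(n)$ arcs are deleted at every half. So each half is free in $o(n)$ of the forests $F_i\cup J_i$. Hence all but $o(n)$ of these forests have $o(n)$ free halves. Call their colours \emph{typical}.

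Now process the ordinary colours in turn. If $i$ is typical, delete each arc of $J_i$ independently with probability $p$. Otherwise delete all of $J_i$. Add the rest of $J_i$ to $F_i$. The result satisfies (A1), and it satisfies (A2) by the choice of $A_i$. We claim that it can be extended to a Hamilton cycle by uncoloured arcs of $R^*$.

By Chernoff's bound, with high probability no half is free in more than $2pn$ of the forests obtained in this way. As long as this holds, by (R2) and (S) the uncoloured part of each $R^*[W^*]$ is $c/8$-cut-dense with degrees $\rho k\pm3pn$. If $i$ is not typical, then all but $o(n)$ halves are free, and Lemma~\ref{lem:complete} applies. If $i$ is typical, apply Lemma~\ref{lem:sample} to this graph, with the arcs of $J_i$ as the pairs. The set of free halves in $W$ differs from the random set in that lemma in $o(n)$ elements. So except with probability $\exp(-n^{1/5})$, it has size $p|W^*|\pm o(n)$ and induces a $c'$-cut-dense graph with degrees $p(\rho k\pm4pn)$, where $c'$ depends only on $c$. Since $p\ll c'$, Lemma~\ref{lem:complete} again applies. Thus we can complete all ordinary colours to Hamilton cycles.

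\step{Step 5: completing the special colours.} Let $R'$ be the set of arcs which are still uncoloured. A half which belongs to $\ell$ groups has degree exactly $\ell t$ in $R'$. Its degree in $R\setminus R'$ is at most $2pn$, and so its degree in $R'\setminus R$ is at most $3pn$. We will partition $R'$ into $t$-regular bipartite graphs $R'_g$ with sides $X^g$ and $Y^g$. Fix a block $W$, and write its groups as $(a,b)$.

For $a,b\ge1$, assign all arcs of $R'$ between $X_a$ and $Y_b$ to the group $(a,b)$. A half $h\in X_a$ then needs $t/2\pm4pn$ further arcs in each of its $N$ groups. These numbers sum to the number of arcs of $R'$ from $h$ to $Y_0$. Distribute those arcs accordingly, uniformly at random. Do this independently for all $h\in X_a$ and all $a\ge1$, and likewise for the halves in $Y_1,\dots,Y_N$. With high probability, each $h\in X_0\cup Y_0$ now needs $f_g(h)=t/2\pm\sqrt pn$ further arcs in each group $g$. Note that $\sum_gf_g(h)$ is the degree of $h$ in $R'[X_0\cup Y_0]$. Moreover, for $g=(a,b)$,
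\begin{equation}\label{eq:hub}
\sum_{h\in X_0}f_g(h)=t|X_0|-ts+e_{R'}(X_a,Y_b)=\sum_{h\in Y_0}f_g(h).
\end{equation}

Partition $R'[X_0\cup Y_0]$ into graphs $B_g$ by placing the arcs of $R_g$ in $B_g$, and the arcs outside $R$ arbitrarily. Order the groups. We correct the degrees of each $B_g$ to $f_g$ by exchanging arcs with the next graph $B_{g'}$. The last graph then has the correct degrees automatically. Throughout, all degrees are within $2N^2\sqrt pn$ of their targets.

To make the exchange, direct $B_g$ from $Y_0$ to $X_0$ and $B_{g'}$ from $X_0$ to $Y_0$. We need a set of arcs in which outdegree minus indegree equals $f_g(h)-d_{B_g}(h)$ at each $h\in X_0$, and the negative of this at each $h\in Y_0$. These demands sum to zero by~\eqref{eq:hub}. The demands, and the differences between in- and outdegrees, are at most $p^{1/3}n$ in absolute value. The graph $B_{g'}$ is $c/8$-cut-dense. So a cut whose smaller side has size $j$ contains at least $(cjs/8-p^{1/3}nj)/2\ge p^{1/3}nj$ arcs in each direction. Hence the required set exists by the max-flow min-cut theorem. We may take it to be acyclic, and then it has at most $p^{1/7}n^2$ arcs by Lemma~\ref{lem:acyclic}. Move each of its arcs to the other of the two graphs.

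This defines the $t$-regular graphs $R'_g$. Each $B_g$ was changed at most twice. So by (R1) and (S), the graph $R'_g$ induces $c/8$-cut-dense graphs on $X_0\cup Y_0$ and on $X_a\cup Y_b$. Each vertex of either set has at least $t/3$ neighbours in the other. A cut which has few edges must almost respect both sets, and it cannot be close to the cut between them. So by (S), $R'_g$ is cut-dense with a constant depending only on $c$, $\rho$ and $N$. By Step~1, it contains no edge of $\phi_g$. Thus Lemma~\ref{lem:close} decomposes $R'_g$ into $t$ perfect matchings, each forming a single cycle with $\phi_g$. Give one of them to each special colour of $g$. By Step~3, this turns all special colours into Hamilton cycles.
\end{proof}

\section{Proof of Theorems~\ref{thm:frac}, \ref{thm:outline} and~\ref{thm:alg}}\label{sec:proofs}

We need a bound on cuts in two settings. For a digraph with a frame, let $B$ be the bipartite graph of its non-light arcs in a region, and call the blocks \emph{pieces}. For a graph with a frame, let $B$ be a component of the graph formed by its non-light edges on $V\setminus Z$. In this case a \emph{piece} is the set of vertices having a half in a given block. Since the frame is symmetric, a block has the form $A^\pm$, or the form $A^+\cup A'^-$ where $A\cap A'=\emptyset$ and $A'^+\cup A^-$ is another block. So in both settings the pieces partition $V(B)$ into cut-dense graphs, and they are connected by the heavy pairs.

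For $X\subseteq V(B)$, let $\partial X$ be the number of edges of $B$ leaving $X$. Let $X_0$ be a union of pieces for which $j:=|X\triangle X_0|$ is minimal. Put $\|X\|:=j$ if $X_0$ is $\emptyset$ or $V(B)$, and $\|X\|:=j+K$ otherwise. By (F1) we have $\partial X\ge\alpha\nu nj/8$. In the second case, (F5) also gives $\partial X\ge(K-j)n$. Hence
\begin{equation}\label{eq:cut}
\partial X\ge\nu^2n\|X\|.
\end{equation}

\begin{lem}\label{lem:orient}
Let $H$ be a graph with a frame, whose light edges are oriented so as to form a disjoint union of skeletons. Then the other edges can be oriented so that the resulting digraph keeps the frame, and so that $b(v):=d^+(v)-d^-(v)$ satisfies $|b(v)|\le1$ for each vertex $v$ and $|\sum_{v\in U}b(v)|\le1$ for each cell $U$.
\end{lem}

\begin{proof}
We already have $b=0$ on $Z$. Let $B$ be a component as above. The set $V(B)^\pm$ is a union of regions. So by (A1), equally many tails and heads of light arcs lie in $V(B)$. In particular, an even number of vertices of $B$ have odd degree in $H$. List them cell by cell, and prescribe $b=1$ and $b=-1$ alternately. Prescribe $b=0$ at the other vertices.

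Independently with probability $1/2$, give each edge of $B$ a uniformly random orientation. At most $2^mn^j$ sets $X$ have a given value of $j$. So by~\eqref{eq:cut} and Chernoff's bound, with high probability the following holds for every $X$: at least $\partial X/3$ of the edges leaving $X$ are unoriented, and the numbers of those oriented in the two directions differ by at most $\partial X/10$. With high probability the oriented edges also guarantee (F1) and (F5), up to constant factors. The other conditions do not depend on the orientation.

Let $b'(v)$ be $b(v)$ minus the current difference between the outdegree and the indegree of $v$. Then $b'$ sums to zero on $V(B)$, and $b'(v)$ has the parity of the number of unoriented edges at $v$. The contribution of $b$ and of the light arcs also sums to zero on $V(B)$, so by (F4) its sum over $X$ is at most $2\delta n\|X\|$. Thus $\sum_{v\in X}b'(v)\le\partial X/3$ for all $X$. By the max-flow min-cut theorem, the remaining edges have an orientation in which outdegree minus indegree equals $b'$.
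\end{proof}

Every outline cycle on a partition $\cP$ of $V$ is the image of a Hamilton cycle of $\vec K$, ignoring orientations in the undirected case. Indeed, an Euler tour visits each class $U$ exactly $|U|$ times, and we can assign the vertices of $U$ to these visits.

\begin{proof}[Proof of Theorem~\ref{thm:outline}]
We have already seen that the condition is necessary. If $n$ is bounded, take the partition into singletons. Otherwise, find a frame by Lemma~\ref{lem:frame} and a partition $\cP$ by Lemma~\ref{lem:kernel}. As the constants come from a finite list, $|\cP|$ is bounded in terms of $\alpha$.

Suppose that $G/\cP$ decomposes into outline cycles. There are $k$ of them. Lift each to a Hamilton cycle of $\vec K$ and apply Lemma~\ref{lem:split}. Whether an edge is light depends only on the classes of its ends. So the resulting $k$ skeletons and the packets satisfy the hypothesis of Lemma~\ref{lem:kernel} with $c=0$. Hence the light edges of $G$ can be partitioned into $k$ skeletons. If $G$ is a graph, orient it by Lemma~\ref{lem:orient}. The result is regular, as all degrees of $G$ are even. Now apply Lemma~\ref{lem:key}.
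\end{proof}

For edge weights $w$ on $G$, let $w/\cP$ record the total weight between each pair of classes of $\cP$.

\begin{lem}\label{lem:round}
For every $\alpha>0$ there are $C$ and $M$ such that the following holds for large $n$. Let $G$ be a graph or digraph with edge weights in $[0,1]$ which form a $k$-weighting $w$, where $k\ge\alpha n$. Then there is a partition $\cP$ of $V$ into at most $M$ classes, computable in polynomial time if $w$ is rational, with the following property. If $w/\cP$ is $k$ times a convex combination of outline cycles, then $\ham(G)\ge k-C$.
\end{lem}

\begin{proof}
Take a frame for $w$.

\step{Step 1: rounding the weights.} If $G$ is a graph, orient it arbitrarily for the purposes of this step. Let each of $U,U'$ be a cell or a singleton of $Z$, and consider the weighted bipartite graph of edges from $U$ to $U'$. By the integrality of flows, we can round its weights to $0$ or $1$ so that each degree, and the total weight, changes by at most $1$. Let $H_1$ be the resulting graph.

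If $(U,U')$ is inner, we modify $H_1$. Form $H_0$ by including each edge independently with probability equal to its weight. With high probability, this changes all degrees by $o(n)$ and the weight between any two sets by $o(n^2)$. Switch $H_1$ along cycles alternating between $H_1\setminus H_0$ and $H_0\setminus H_1$ as long as possible. This does not change its degrees. By Lemma~\ref{lem:acyclic}, in the end $H_1$ differs from $H_0$ in $o(n^2)$ edges.

Let $H\subseteq G$ be the union of all the graphs $H_1$. By (S), it keeps the frame. Apply Lemma~\ref{lem:kernel} to the set $\Gamma$ of light edges of $H$ to obtain $\cP$. No randomness was used in constructing $\Gamma$. Between any two classes of $\cP$, the number of edges of $H$ differs from the weight by at most some $C_1=O(1)$.

\step{Step 2: finding skeletons.} Suppose that $w/\cP$ is $k$ times a convex combination of outline cycles. Lift these to Hamilton cycles of $\vec K$ and apply Lemma~\ref{lem:split}. This expresses the light part of $w/\cP$ as a non-negative combination of images of skeletons and packets, in which the coefficients of the skeletons sum to $k$. Collecting skeletons with the same image, and likewise packets, we may assume that there are $O(1)$ terms.

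Replace each coefficient $\lambda$ by $\max\{0,\lfloor\lambda-C_1\rfloor\}$. The resulting family has at most as many edges as $\Gamma$ between any two classes, and it falls short by only $O(1)$ edges in total. Make up the difference with single arcs. By Lemma~\ref{lem:kernel}, all but $O(1)$ edges of $\Gamma$ can be partitioned into $k_1$ skeletons, where $k-O(1)\le k_1\le k$.

Delete the other light edges, and apply Lemma~\ref{lem:orient} if $H$ is a graph. We obtain a digraph $D_1$ which keeps the frame. Write the degree in $D_1$ of a half $h\notin Z^\pm$ as $k+a(h)$. For a function $f$ on a set $X$ of halves, let $f\langle X\rangle$ be its sum over the positive halves minus its sum over the negative halves. By Step~1 and Lemma~\ref{lem:orient}, there is a positive $C_2=O(1)$ such that $|a(h)|\le C_2$ for all $h$, and $|a\langle X_0\rangle|\le C_2$ for every union $X_0$ of blocks.

\step{Step 3: making the digraph regular.} Choose any skeleton. For each half outside $Z^\pm$ which it covers, choose another skeleton in which this half is free. This is possible by (F4). Every half outside $Z^\pm$ is then free in one of the chosen skeletons. Do this $\lceil4C_2/\nu^2\rceil$ times with new skeletons, and delete the arcs of all chosen skeletons.

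Suppose that $k-t$ skeletons remain, so $4C_2/\nu^2\le t=O(1)$. The halves in $Z^\pm$ now have degree $k-t$. Any other half $h$ has degree $k-t+q(h)$, where
\[
q(h):=t+a(h)-\ell'(h)
\]
and $\ell'(h)$ is its degree in the deleted skeletons. By our choice, $0\le q(h)=O(1)$. We claim that some set of non-light arcs has degree $q(h)$ at every $h$.

Fix a region $\Omega$. Let $d_0(h)$ and $\ell(h)$ be the numbers of non-light and light arcs of $D_1$ at $h$. Then $q(h)$ equals $d_0(h)$ minus the number of remaining skeletons in which $h$ is free. So $q\langle\Omega\rangle=0$ by (A1). For $X\subseteq\Omega$, write $\partial X=\partial^+X+\partial^-X$ according to whether the end in $X$ is positive or negative. By the max-flow min-cut theorem, it suffices to show that $q\langle X\rangle\le\partial^+X$ for all $X$. We have $d_0\langle X\rangle=\partial^+X-\partial^-X$ and
\[
q-\frac tkd_0=\Big(1-\frac tk\Big)a-\ell'+\frac tk\ell.
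\]
The total of $\ell'$ is at most $2L_1t$, and the total of $\ell$ is at most $2Ln$. Hence
\[
q\langle X\rangle\le\frac tk(\partial^+X-\partial^-X)+C_2(\|X\|+1)+3L_1t.
\]
If $\|X\|\ge6L_1/\nu^2$, then by~\eqref{eq:cut} the last two terms sum to at most $t\,\partial X/k$. So $q\langle X\rangle\le2t\,\partial^+X/k\le\partial^+X$. Otherwise $X$ or $\Omega\setminus X$ has size $O(1)$. In the first case, either $X$ has no positive half and $q\langle X\rangle\le0$, or $\partial^+X\ge\nu^2n/2\ge q\langle X\rangle$ by (F1). In the second case we argue in the same way with the negative halves of $\Omega\setminus X$. This proves the claim.

Deleting these arcs leaves a regular digraph of semidegree $k-t$ whose light arcs form $k-t$ skeletons. We have deleted $O(1)$ arcs at each vertex, and $K$ is much larger than this, so the digraph keeps the frame. By Lemma~\ref{lem:key} (with $\alpha/2$ in place of $\alpha$), it has a Hamilton decomposition.
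\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frac}]
By increasing $C$, we may assume that $n$ is large. Let $k:=\lfloor\ham^*(G)\rfloor\ge\alpha n/2$, and take a fractional packing of total weight $k$. Give each edge the total weight of the cycles through it. This is a $k$-weighting $w$, and $w/\cP$ is $k$ times a convex combination of outline cycles for every partition $\cP$. So the first assertion follows from Lemma~\ref{lem:round}. The second follows since $\alpha$ is arbitrary and $\ham(G)\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
We may assume that $n$ is large. For (i), compute the partition $\cP$ of Theorem~\ref{thm:outline}. A multigraph on $\cP$ with at most $n^2$ edges is described by one of at most $(n^2+1)^{M^2}$ matrices. So in polynomial time we can list the outline cycles, and then successively all sums of $2,3,\dots,k$ of them, where $k$ is the semidegree. It remains to check whether $G/\cP$ occurs.

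For (ii), let $\Pi$ be the polytope of all $w\in[0,1]^{E(G)}$ which are $k$ times a convex combination of Hamilton cycles of $G$. Given a separation oracle for $\Pi$, the ellipsoid method finds a point of $\Pi$ or shows that $\Pi$ is empty in polynomial time~\cite[Chapter~6]{GLS}. We use the standard round-or-cut device and answer a query $w$ as follows.

If $w$ violates a degree equation or one of the bounds $0\le w\le1$, return this constraint. Otherwise compute the partition $\cP$ of Lemma~\ref{lem:round}. The convex hull of the outline cycles on $\cP$ has bounded dimension and polynomially many vertices, so we can list a system of inequalities defining it. If $(w/\cP)/k$ satisfies all of them, stop and assert that $\ham(G)\ge k-C$. This is correct by Lemma~\ref{lem:round}. If not, then a violated inequality separates $w$ from $\Pi$, and its size is polynomial in $n$.

We apply the same test to any point returned by the ellipsoid method. Every point of $\Pi$ makes us stop. So if we never stop, then $\Pi$ is empty and $\ham(G)<k$.
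\end{proof}

\end{document}
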